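# Optimal approximation of determinant maximization: base $e^{1/e}$ in FPT time, base $e$ in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ohsaka proved that, under the Parameterized Inapproximability Hypothesis (PIH), it is W[1]-hard to approximate the largest $k\times k$ principal minor of a positive semidefinite matrix within $2^{c\sqrt k}$. We improve this factor to $(e^{1/e}-\varepsilon)^k$ and give a matching fixed-parameter algorithm with ratio $(1+\varepsilon)e^{k/e}$. We also show that a ratio of $(e-\varepsilon)^k$ is NP-hard, so Nikolov's polynomial-time algorithm has the optimal base. Finally, Ohsaka's bound holds without PIH, while any exponential lower bound for fixed-parameter estimation implies the weak form of PIH.

## 1. Introduction

In Determinant Maximization we are given a positive semidefinite (PSD) matrix $A\in\mathbb Q^{N\times N}$ and an integer $k$, and we seek $\mathrm{OPT}=\max_{|S|=k}\det A_S$. We view $A$ as the Gram matrix of $N$ *input vectors*. The parameter is $k$, and approximation ratios are at least 1.

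Gap-2CSP$_\delta$ asks whether a binary constraint satisfaction instance is satisfiable, or every assignment violates more than a $\delta$ fraction of its constraints. There is at most one constraint per pair of variables, and the parameter is the number of variables. PIH [LRSZ] says that this problem is W[1]-hard for some $\delta>0$. *Weak PIH* says that it is not fixed-parameter tractable (FPT) for some $\delta>0$.

### Previous results

- Ohsaka [O, Theorem 5.1] proved under PIH that a ratio of $2^{c\sqrt k}$ is W[1]-hard for some $c>0$, even for matrices with unit diagonal. I know of no later improvement.
- Nikolov [N] achieves ratio $e^{k+o(k)}$ in polynomial time. I know of no FPT algorithm with a smaller base.
- A ratio of $\rho^k$ is NP-hard for some constant $\rho>1$ [K, ÇM, DEFM]. Papers from December 2026 still quote this bound alongside Nikolov's [BLSX, AFLLP].

### New results

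**Theorem 1.** Fix $1<\rho<e^{1/e}$ and $\delta_0>0$. Gap-2CSP$_{\delta_0}$ has a deterministic FPT reduction to distinguishing $\mathrm{OPT}\ge\tau$ from $\mathrm{OPT}<\rho^{-k}\tau$, where $A$ has unit diagonal and $\tau$ is part of the input. Hence, under PIH, a ratio of $\rho^k$ is W[1]-hard. The same holds for distinguishing $\mathrm{OPT}=1$ from $\mathrm{OPT}<2^{-k/4}$.

**Theorem 2.** For $0<\varepsilon<1$, a deterministic algorithm finds a $k$-set $S$ with $\det A_S\ge(1-\varepsilon)e^{-k/e}\,\mathrm{OPT}$ in time $2^{\mathrm{poly}(k/\varepsilon)}\,\mathrm{poly}(|A|)$, where $|A|$ is the bit length of $A$.

**Theorem 3.** Fix $1<\rho<e$. Given unit vectors in $\mathbb Q^k$, it is NP-hard to distinguish $\mathrm{OPT}=1$ from $\mathrm{OPT}<\rho^{-k}$.

Weak PIH follows from the Exponential Time Hypothesis (ETH) [GLRSW], but a refutation of ETH has been announced [OAI]. Nothing here uses ETH or its refutation. The next theorem shows where PIH is needed.

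**Theorem 4.**

(a) For every computable nondecreasing unbounded $g\ge1$, it is W[1]-hard to distinguish $\mathrm{OPT}=1$ from $\mathrm{OPT}\le2^{-k/g(k)}$, for matrices with unit diagonal.

(b) If weak PIH fails, then for every $\rho>1$, OPT can be estimated within $\rho^k$ in FPT time.

Thus the infimum of the bases achievable for FPT estimation is $e^{1/e}\approx1.4447$ if weak PIH holds, and 1 otherwise.

### Notation

For a matrix $V$, let $\Delta(V)=\det(V^\top V)$ and $\sigma(V)=\min_{\|z\|=1}\|Vz\|$. We write $\|\cdot\|$ and $\|\cdot\|_F$ for the operator and Frobenius norms. We use the inequalities of Hadamard and Fischer, and concavity of $\ln\det$ in the form
$$\ln\det(F+C)\le\ln\det F+\operatorname{tr}(F^{-1}C)\qquad(F\succ0,\ F+C\succeq0).\tag{1}$$

## 2. The algorithm: proof of Theorem 2

The algorithm finds vectors that imitate an optimal solution inside a small subspace and are mutually orthogonal outside it. The following lemma bounds the resulting loss.

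**Lemma 5.** For PSD $k\times k$ matrices $F$ and $K$,
$$\det(F+K)\le e^{k/e}\det(F+\operatorname{diag}K).$$

*Proof.* By continuity and diagonal scaling, assume $\operatorname{diag}K=I$. Pass to an orthonormal eigenbasis of $F$, with eigenvalues $f_i$. In this basis $K$ has diagonal entries $d_i\ge0$ with sum $k$. By Hadamard's inequality,
$$\frac{\det(F+K)}{\det(F+I)}\le\prod_i\frac{f_i+d_i}{f_i+1}\le\prod_i\max(1,d_i)\le\prod_ie^{d_i/e}=e^{k/e}.\qquad\square$$

### Normalization

Assume $\operatorname{rank}A\ge k$, since otherwise $\mathrm{OPT}=0$. For $V$ with $k$ independent columns, let $h_j(V)$ be the distance from column $j$ to the span of the others, and let $h(V)=\min_jh_j(V)$. The diagonal entries of $(V^\top V)^{-1}$ are $h_j(V)^{-2}$, so $\sigma(V)\ge h(V)/\sqrt k$.

If $x=Vc+r$ with $r\perp V$, then replacing column $j$ by $x$ multiplies $\Delta(V)$ by
$$c_j^2+\|r\|^2/h_j(V)^2.$$

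We first run the standard local search. Start from any independent $k$-set, and exchange one vector whenever this multiplies $\Delta$ by more than 4. This takes polynomial time, because nonzero principal minors lie between $2^{-\mathrm{poly}(|A|)}$ and $2^{\mathrm{poly}(|A|)}$.

Call the result $B$, and scale the input so that $h(B)=1$. Every input vector then satisfies
$$x=Bc(x)+r(x),\qquad r(x)\perp B,\quad\|c(x)\|_\infty\le2,\quad\|r(x)\|\le2.$$

Let $V=(v_1,\dots,v_k)$ be optimal. We need two facts about it.

1. The projection of $B$ onto the span of $V$ is $VC$ with all $|C_{ij}|\le1$. This follows from the exchange formula.
2. $\sigma(V)\ge k^{-3/2}$. Indeed, choose $j$ with $h_j(V)=h(V)$. By optimality, every input vector is within $h(V)$ of the span of the other $k-1$ columns. Hence $k^{-1/2}\le\sigma(B)\le\sqrt k\,h(V)$, so $h(V)\ge1/k$.

### The search tree

Put $\eta=\varepsilon/(20k^4)$ and $T=\lceil4k/\eta^2\rceil$. A node of the tree is a sequence $x_1,\dots,x_t$ of input vectors, with $t\le Tk$. Let $P_t$ be the projection onto the span of $r(x_1),\dots,r(x_t)$. At this node, the *signature* of an input vector $x$ is
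$$\bigl(c(x),\ P_tr(x),\ \|(I-P_t)r(x)\|\bigr).$$

In a Gram–Schmidt basis, a signature has at most $k+t+1$ coordinates, all in $[-2,2]$. Partition this cube by a rational grid into $2^{\mathrm{poly}(k/\varepsilon)}$ cells of diameter at most $\eta$. For each cell containing a signature, create one child by appending one input vector whose signature lies in that cell.

Output the best $k$ consecutive vectors occurring in any node.

The tree has $2^{\mathrm{poly}(k/\varepsilon)}$ nodes. Signature coordinates are signed square roots of rationals computable from $A$ in polynomial time, so they can be compared exactly with the grid.

### Analysis

Follow the path that successively chooses the cells of $v_1,\dots,v_k,v_1,\dots,v_k,\dots$. We use an energy-increment argument, as in regularity lemmas. Since $\sum_i\|r(v_i)\|^2\le4k$, some $t\in\{0,k,\dots,(T-1)k\}$ satisfies
$$\sum_i\|(P_{t+k}-P_t)r(v_i)\|^2\le\eta^2.\tag{2}$$

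For $i\in[k]$ define
$$y_i=x_{t+i},\qquad u_i=Bc(y_i)+P_tr(v_i),$$
$$w_i=(I-P_t)r(v_i),\qquad z_i=(I-P_{t+i-1})r(y_i).$$
The vector $z_i$ lies in the range of $P_{t+i}-P_{t+i-1}$. So $z_i=\|z_i\|e_i$ for orthonormal vectors $e_i$ that are orthogonal to every $u_j$. If $z_i=0$, take $e_i$ in a new dimension. Every $w_i$ is also orthogonal to every $u_j$.

Let $Y$, $\hat V$ and $\hat Y$ have columns $y_i$, $u_i+w_i$ and $u_i+\|w_i\|e_i$, respectively. Let $U$ and $W$ have columns $u_i$ and $w_i$.

*From $V$ to $\hat V$.* We have $\hat V=V+BR$, where $R$ has columns $c(y_i)-c(v_i)$. The projection of $\hat V$ onto the span of $V$ is $V(I+CR)$, and $\|CR\|\le k^{3/2}\eta$. Therefore
$$\Delta(\hat V)\ge(1-k^{3/2}\eta)^{2k}\,\mathrm{OPT},\qquad\sigma(\hat V)\ge\tfrac12k^{-3/2}.$$

*From $\hat V$ to $\hat Y$.* Their Gram matrices are $U^\top U+W^\top W$ and $U^\top U+\operatorname{diag}(W^\top W)$. Lemma 5 gives $\Delta(\hat Y)\ge e^{-k/e}\Delta(\hat V)$. Since $W^\top W\preceq k\operatorname{diag}(W^\top W)$, we also have $\sigma(\hat Y)\ge\frac12k^{-2}$.

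*From $\hat Y$ to $Y$.* At depth $t+i-1$, the signatures of $y_i$ and $v_i$ are within $\eta$. Together with (2), this gives
$$\|P_{t+i-1}r(y_i)-P_tr(v_i)\|\le2\eta,\qquad\bigl|\|z_i\|-\|w_i\|\bigr|\le2\eta.$$
Thus $\|Y-\hat Y\|\le4\sqrt k\,\eta$, and $\|Yz\|\ge(1-8k^{5/2}\eta)\|\hat Yz\|$ for all $z$. Hence $\Delta(Y)\ge(1-8k^{5/2}\eta)^{2k}\Delta(\hat Y)$.

Combining the three steps,
$$\Delta(Y)\ge(1-18k^{7/2}\eta)\,e^{-k/e}\,\mathrm{OPT}\ge(1-\varepsilon)e^{-k/e}\,\mathrm{OPT}.$$
In particular, the $y_i$ are distinct. $\square$

## 3. Common setup for Theorems 1 and 3

### Label Cover

An instance consists of:

- a simple bipartite graph $(\mathcal I,\mathcal J,E)$ with left degree $D$ and right degree $n$;
- nonempty label sets $\Sigma_i\subseteq[Q]$ for $i\in\mathcal I$;
- maps $\pi_{ij}:\Sigma_i\to[Q]$ for $ij\in E$.

Its value is the maximum, over labelings $\alpha_i\in\Sigma_i$ and $\beta_j\in[Q]$, of the fraction of edges with $\pi_{ij}(\alpha_i)=\beta_j$.

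**Fact A.** For constants $\delta_0,\delta>0$, Gap-2CSP$_{\delta_0}$ reduces in polynomial time to distinguishing value 1 from value at most $\delta$. The degrees are fixed constants, and the graph has size polynomial in the number of variables. The same Label Cover gap is NP-hard with constant degrees and constant $Q$.

This is the standard construction. Make the constraint graph regular and loopless by expander replacement [PY], pass to the constraint–variable game, and repeat it in parallel a constant number of times. For projection games, the rate of decay under repetition does not depend on the alphabet [R]. The NP-hardness starts from the PCP theorem [AS, ALMSS].

Replacing each left vertex by $M$ identical copies multiplies $n$ by $M$. It preserves $D$, $Q$, $\mathcal J$ and the value. We use this to make $n$ large.

Fix a small rational $\gamma\in(0,\frac12)$ and put
$$\delta=\gamma^6,\qquad k=|E|=D|\mathcal I|=n|\mathcal J|.$$
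Grouping edges by their right endpoint splits $\mathbb R^E$ into *blocks* $\mathbb R^n$, one for each $j\in\mathcal J$.

### Items

Fix a rational orthogonal $D\times D$ matrix $H$ whose squared entries are at most $3/D$. It exists because the discrete Hartley matrix has squared entries at most $2/D$, and rational matrices are dense in each component of the orthogonal group, by the Cayley transform.

An *item* is a triple $s=(i,u,a)$ with $i\in\mathcal I$, $u\in[D]$ and $a\in\Sigma_i$. If $j$ is the $t$-th neighbor of $i$, put $h_{sj}=H_{ut}$ and $\pi_{sj}=\pi_{ij}(a)$. Define unit vectors
$$y_s=\sum_{j\sim i}h_{sj}\,e_{ij}\in\mathbb R^E,\qquad x_s=\sum_{j\sim i}h_{sj}\,e_{ij}\otimes e_{\pi_{sj}}\in\mathbb R^E\otimes\mathbb R^Q.$$
For a set $S$ of items, $Y_S$ and $X_S$ are the matrices with these columns.

A labeling $(\alpha,\beta)$ of value 1 gives the *honest set* $S=\{(i,u,\alpha_i):i\in\mathcal I,\ u\in[D]\}$. It has $k$ items, $Y_S$ is orthogonal, and $\pi_{sj}=\beta_j$ throughout.

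Now let $S$ be any set of $k$ items. Call a left vertex *heavy* if it carries more than $D/\gamma$ items of $S$, and *light* otherwise. At most $\gamma k$ edges meet heavy vertices.

Let $S_0$ be the set of items of $S$ at light vertices. Let $m_{jb}$ count the items $s\in S_0$ at neighbors of $j$ that have $\pi_{sj}=b$. If the value is at most $\delta$, then
$$\sum_j\max_bm_{jb}\le D\delta k/\gamma.\tag{3}$$
Indeed, for every right labeling $\beta$,
$$\sum_jm_{j\beta_j}\le\frac D\gamma\sum_i\max_{a\in\Sigma_i}\#\{j\sim i:\pi_{ij}(a)=\beta_j\}\le\frac D\gamma\,\delta k.$$

### Random matrices

**Fact B** [M, Theorem 5.17]. Let $f$ be a function of independent Haar-distributed matrices in $SO(n)$. Suppose $f$ is $L$-Lipschitz for the $\ell_2$-sum of the Frobenius metrics. Then
$$\Pr[f\ge\mathbb Ef+t]\le\exp\bigl(-(n-2)t^2/(24L^2)\bigr).$$

Let $\Pi$ be a uniformly random rank-$m$ orthogonal projection of $\mathbb R^n$. Its $t\times t$ principal minors have the same distribution and sum to $\binom mt$. So for $|T|=t$,
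$$\mathbb E\det\Pi_T=\binom mt\Big/\binom nt.\tag{4}$$

The next lemma uses the sign cancellation behind the Godsil–Gutman permanent estimator.

**Lemma 6.** Let $G$ be a bounded random symmetric matrix whose law is invariant under conjugation by diagonal $\pm1$ matrices. Suppose a constant $C_0$ and diagonal matrices $\Lambda_\beta$ satisfy
$$\mathbb E\det G_T\le C_0\sum_\beta\det(\Lambda_\beta)_T$$
for every index set $T$, including the empty set. Then for every fixed $X$ and every fixed PSD $K$,
$$\mathbb E\det(K+X^\top GX)\le C_0\sum_\beta\det(K+X^\top\Lambda_\beta X).$$

*Proof.* Stack $K^{1/2}$ above $X$ to form $\tilde X$. By Cauchy–Binet,
$$\det(K+X^\top GX)=\sum_{T,T'}\det\tilde X_{T,*}\;\det(I\oplus G)_{T,T'}\;\det\tilde X_{T',*}.$$
A term with $T\ne T'$ has mean zero, as we see by flipping the sign of an index in $T\setminus T'$. The terms with $T=T'$ have nonnegative coefficients $(\det\tilde X_{T,*})^2$. Apply the hypothesis to each of them, and use the same expansion with $\Lambda_\beta$ in place of $G$. $\square$

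## 4. Parameterized hardness: proof of Theorem 1

We realize the extreme case of Lemma 5. There, $K$ is concentrated on a subspace of dimension about $k/e$, and $F$ is very large on its complement.

### Construction

Fix rationals $p\in(0,1)$ and $\lambda\ge1/p$. Put
$$q=1-p,\qquad\kappa=\frac{q\lambda}{1+\lambda},\qquad\theta=\frac\kappa{1-\kappa}.$$
We consider only values of $n$ for which $pn$ and $\kappa n$ are integers.

Let $P$ project onto the first $pn$ coordinates of each block. For $O=\bigoplus_jO_j$ with $O_j\in SO(n)$, put $\Pi=O^\top PO$. Give item $s$ the vector
$$v_s=\sqrt\lambda\,(I-P)Oy_s\ \oplus\ p^{-1/2}(PO\otimes I)x_s.$$
The Gram matrix $A$ is rational when $O$ is, and
$$A_S=\lambda Y_S^\top(I-\Pi)Y_S+p^{-1}X_S^\top(\Pi\otimes I)X_S.$$

For an honest set, all labels within a block agree, so $X_S^\top(\Pi\otimes I)X_S=Y_S^\top\Pi Y_S$. Hence
$$\det A_S=\lambda^{qk}p^{-pk}.\tag{5}$$

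### Choosing $O$

A *pattern* is a list of at most $k$ formal items $s=(i,u,(\pi_{sj})_{j\sim i})$ with $\pi_{sj}\in[k]$. We require that it has at most $D/\gamma$ items at each left vertex and satisfies (3). The formulas above define vectors and a Gram matrix for any pattern.

There are at most $(k^{D+1}+1)^k$ patterns, and they depend only on the graph and $\gamma$. If the instance has value at most $\delta$, then every $A_{S_0}$ is the matrix of a pattern. To see this, rename the at most $k$ labels that occur at each $j$.

**Lemma 7.** Fix the original graph. For all sufficiently large $n$ there is a rational $O$ such that:

(i) $|\Pi_{ee}-p|<\gamma/(2\lambda)$ for every edge $e$;

(ii) $\det(\gamma I+A_S)<(1+\lambda)^{qk}e^{6\gamma k/p}$ for every pattern $S$.

*Proof.* Choose the $O_j$ independently from Haar measure, and fix a pattern $S$. Write $\gamma I+A_S=F+C$, where
$$F=\gamma I+X_S^\top X_S+\lambda Y_S^\top(I-\Pi)Y_S,\qquad C=p^{-1}X_S^\top\bigl((\Pi-pI)\otimes I\bigr)X_S.$$

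*Step 1: the matrix $C$ is small.* Every entry of a block of $\Pi-pI$ has mean zero and variance at most $1/n$. On the diagonal, the beta distribution gives variance $2pq/(n+2)$. Off the diagonal, use symmetry and $\sum_{e'\ne e}\Pi_{ee'}^2=\Pi_{ee}-\Pi_{ee}^2\le\frac14$.

For items $s,s'$ at vertices $i,i'$,
$$C_{ss'}=p^{-1}\sum_{j\sim i,i'}h_{sj}h_{s'j}\,(\Pi-pI)_{ij,i'j}\;\mathbf 1[\pi_{sj}=\pi_{s'j}].$$
The summands are independent. Since $\sum_bm_{jb}\le nD/\gamma$, inequality (3) gives
$$\mathbb E\|C\|_F^2\le\frac9{p^2D^2n}\sum_{j,b}m_{jb}^2\le\frac{9\delta k}{p^2\gamma^2}=\frac{9\gamma^4k}{p^2}.$$
As $\|F^{-1}\|_F\le\sqrt k/\gamma$, we get $\mathbb E\operatorname{tr}(F^{-1}C)\le3\gamma k/p$.

*Step 2: the determinant of $F$.* Consider the binomial probabilities
$$a_t=\binom{qn}t\frac{\lambda^t}{(1+\lambda)^{qn}},\qquad b_t=\binom nt\frac{\theta^t}{(1+\theta)^n}.$$
For $t\le qn$, passing from $t$ to $t+1$ multiplies $a_t/b_t$ by $\lambda(qn-t)/(\theta(n-t))$. This factor decreases in $t$ and equals 1 at $t=\kappa n$. So $a_t/b_t$ is largest at $t=\kappa n$. That point is the mode of $b$, so $b_{\kappa n}\ge1/(n+1)$. Hence $a_t\le(n+1)b_t$ for all $t$, that is,
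$$\lambda^t\binom{qn}t\Big/\binom nt\le(n+1)(1+\lambda)^{qn}(1+\theta)^{-n}\,\theta^t.$$

By (4) and independence of the blocks, Lemma 6 applies to $G=\lambda(I-\Pi)$ with the single diagonal matrix $\theta I$. It gives
$$\mathbb E\det F\le(n+1)^{|\mathcal J|}(1+\lambda)^{qk}(1+\theta)^{-k}\det(\gamma I+X_S^\top X_S+\theta Y_S^\top Y_S).$$
By Hadamard's inequality, the last determinant is at most $(1+\theta+\gamma)^k$. So $\mathbb E\det F\le(1+\lambda)^{qk}e^{2\gamma k}$ for large $n$. Now (1), Step 1 and Jensen's inequality give
$$\mathbb E\ln\det(\gamma I+A_S)\le qk\ln(1+\lambda)+(2+3/p)\gamma k.$$

*Step 3: all patterns at once.* Let $V$ have columns $v_s$ for $s\in S$. Since $\lambda\ge1/p$,
$$\|V(O)-V(O')\|_F^2\le\lambda\sum_s\sum_jh_{sj}^2\|(O-O')e_{ij}\|^2\le\frac{3\lambda}\gamma\|O-O'\|_F^2.$$
The gradient of $V\mapsto\ln\det(\gamma I+V^\top V)$ is $2V(\gamma I+V^\top V)^{-1}$, which has Frobenius norm at most $\sqrt{k/\gamma}$. So $\ln\det(\gamma I+A_S)$ is a Lipschitz function of $O$ with constant $\sqrt{3\lambda k}/\gamma$.

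By Fact B, it exceeds its mean by $\gamma k$ with probability $\exp(-\Omega(nk))$. There are $\exp(O(k\log k))$ patterns, and $k=n|\mathcal J|$ with $D$ and $\mathcal J$ fixed. So (ii) holds with probability tending to 1.

The same is true of (i), by Fact B applied to the 2-Lipschitz functions $\pm\Pi_{ee}$. Both conditions are open, so some rational $O$ satisfies them. $\square$

For rational $O$, conditions (i) and (ii) are decidable, since the right side of (ii) is a computable irrational number. The reduction enumerates pairs $(n,O)$ until one passes. This search sees only the original graph. Its running time, and the resulting $k$, are therefore bounded by a computable function of the parameter.

### Soundness

Suppose the value is at most $\delta$. Let $|S|=k$ and $S_1=S\setminus S_0$. The columns of $Y_{S_1}$ are supported on edges at heavy vertices, so $\operatorname{rank}Y_{S_1}\le\gamma k$.

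Let $F_1$ act as $I$ on $\ker Y_{S_1}$ and as $\gamma^{-1}I$ on its orthogonal complement. Then
$$\operatorname{tr}\bigl(F_1^{-1}\,\lambda Y_{S_1}^\top(I-\Pi)Y_{S_1}\bigr)\le\gamma\lambda|S_1|.$$
By (i), the rest of $\gamma I+A_{S_1}$ is a PSD matrix of trace at most $(1+2\gamma)|S_1|$. Applying (1) at $F_1$ gives
$$\ln\det(\gamma I+A_{S_1})\le\gamma k\bigl(\ln(1/\gamma)+\lambda+2\bigr).$$
Together with (ii) for $S_0$ and Fischer's inequality, this yields
$$\det(\gamma I+A_S)<(1+\lambda)^{qk}e^{\xi k},\qquad\xi=\gamma\bigl(\ln(1/\gamma)+\lambda+2+6/p\bigr).\tag{6}$$

### The gap

By (i), every diagonal entry of $A$ is within $\gamma/2$ of $1+q\lambda$. Raise all diagonal entries to the largest one. The new matrix lies between $A$ and $A+\gamma I$, so (5) remains a lower bound and (6) remains an upper bound. Then rescale to unit diagonal.

The ratio of (5) to (6) is the $k$-th power of
$$p^{-p}\Bigl(\frac\lambda{1+\lambda}\Bigr)^qe^{-\xi}.$$
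Choose $p$ close to $1/e$, then $\lambda$ large, then $\gamma$ small. This makes the expression exceed any given $\rho<e^{1/e}$.

For the last assertion of Theorem 1, take $p=1/4$ and $\lambda=4$. All diagonal entries of $A$ then equal 4, and an honest set has $A_S=4I$. The base is $(256/125)^{1/4}e^{-\xi}$, which exceeds $2^{1/4}$ for small $\gamma$. $\square$

## 5. NP-hardness: proof of Theorem 3

Here each right label gets its own random orthonormal basis. Consistent labels preserve orthogonality. Inconsistent labels make the selected vectors behave like $k$ random unit vectors, whose expected squared determinant is $k!/k^k\approx e^{-k}$.

Start from the NP-hard instances of Fact A, so that $D$, $Q$ and the original right degree are constants. The number $n$ will be a large constant. Given matrices $O_{j,b}\in SO(n)$ acting on block $j$, define
$$Z(e_{ij}\otimes e_b)=O_{j,b}\,e_{ij},\qquad v_s=Zx_s\in\mathbb R^E=\mathbb R^k.$$
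These are unit vectors. Write $V_S=ZX_S$. For an honest set, $V_S=(\bigoplus_jO_{j,\beta_j})Y_S$ is orthogonal, so $\mathrm{OPT}=1$.

### A fixed selection

**Lemma 8.** Suppose the value is at most $\delta$, and $n$ is large in terms of $Q$ and $\gamma$. For independent Haar matrices $O_{j,b}\in SO(n)$ and each fixed $k$-set $S$,
$$\mathbb E\det(\gamma^2I+V_S^\top V_S)\le e^{-(1-5\gamma)k}.$$

*Proof.* The integrand is nonnegative. We may therefore use Haar measure on the full orthogonal group, at the cost of a factor $2^{Q|\mathcal J|}$. Then $G=Z^\top Z$ has the sign invariance required by Lemma 6.

Consider a principal minor of $G$ within one block, with $t_b$ indices of label $b$. Put $t=\sum_bt_b$. The minor vanishes if $t>n$. Otherwise it is the squared volume of independent random orthonormal frames of sizes $t_b$. Add the frames one at a time, and apply (4) to the projection onto the orthogonal complement of the earlier frames. With $(n)_t=n!/(n-t)!$, the expected minor is
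$$\prod_b\frac{(n-t_1-\dots-t_{b-1})_{t_b}}{(n)_{t_b}}=\frac{(n)_t}{\prod_b(n)_{t_b}}.$$

For $0\le u\le n$ we have the two estimates
$$\frac{(n)_u}{n^u}=\frac{n!}{n^n}\cdot\frac{n^{n-u}}{(n-u)!}\le\frac{n!}{n^n}\,e^{\gamma n}\gamma^{u-n},$$
$$\ln\frac{(n)_u}{n^u}\ge n\int_0^{u/n}\ln(1-x)\,dx\ge-\frac{u^2}n.$$
Since $\sum_bt_b^2/n\le\max_bt_b$, the expected minor is at most
$$\frac{n!}{n^n}\,e^{\gamma n}\gamma^{t-n}\sum_be^{t_b}.$$

For $\beta\in[Q]^{\mathcal J}$, let $\Lambda_\beta$ be the diagonal matrix with entry $e$ at the indices $(ij,\beta_j)$ with $i$ light, and 1 elsewhere. Multiply the last bound over all blocks. The edges at heavy vertices contribute a factor of at most $e^{\gamma k}$, so
$$\mathbb E\det G_T\le(n!/n^n)^{|\mathcal J|}e^{2\gamma k}\gamma^{-k}\sum_\beta\det(\gamma\Lambda_\beta)_T.$$
Lemma 6 now gives
$$\mathbb E\det(\gamma^2I+X_S^\top GX_S)\le(n!/n^n)^{|\mathcal J|}e^{2\gamma k}\sum_\beta\det(\gamma I+X_S^\top\Lambda_\beta X_S).$$

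By Hadamard's inequality and (3), each determinant on the right is at most
$$\exp\Bigl(\gamma k+\frac6D\sum_jm_{j\beta_j}\Bigr)\le e^{2\gamma k}.$$
The expectation over $SO(n)$ is therefore at most $(2^QQ\,n!/n^n)^{k/n}e^{4\gamma k}$. Stirling's formula finishes the proof. $\square$

### One choice of matrices for all instances and selections

In this subsection, implicit constants do not depend on $n$ or on the instance.

We have $ZZ^\top=QI$. Also $\|X_S\|^2\le Q$, because the vectors $x_s$ with a common third coordinate $a$ are orthonormal. So the spectrum of $V_SV_S^\top$ lies in $[0,Q^2]$. Fix a polynomial $\phi$ that is within $\gamma$ of $\ln(\gamma^2+x)$ on this interval, and let $\ell$ be its degree. Let $f_{j,S}$ be the trace of the $(j,j)$ block of $\phi(V_SV_S^\top)$.

Call two right vertices adjacent if they share a left neighbor. This graph has bounded degree and is unchanged by copying left vertices. Blocks of $V_SV_S^\top$ between distinct nonadjacent vertices vanish. Hence $f_{j,S}$ is unchanged if we delete all rows of $V_S$ outside the ball of radius $\ell$ around $j$.

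Greedily compute a coloring $\chi$ of $\mathcal J$ with a constant number of colors, such that distinct vertices within distance $2\ell$ get different colors. Put
$$O_{j,b}=R_{\chi(j),b},$$
where $R$ is a family of independent Haar matrices in $SO(n)$. The matrices within each ball are still independent. So $\mathbb Ef_{j,S}$ is the same as in the model of Lemma 8.

As functions of $R$, the $f_{j,S}$ have two properties.

1. *Only $\exp(O(n\log n))$ different functions occur, over all instances, $j$ and $S$.* Name the vertices of the ball by their colors. The function is determined by $\chi(j)$ and by the nonzero columns of $X_S$ restricted to the rows of the ball. There are $O(n)$ such rows and columns. Each column has at most $D$ nonzero entries, all taken from $H$.

2. *Each function is $O(\sqrt n)$-Lipschitz.* The restriction of $V_S$ to the ball has norm at most $Q$ and is $\sqrt Q$-Lipschitz in $R$. By telescoping, the corresponding matrix $\phi(VV^\top)$ is $O(1)$-Lipschitz in Frobenius norm. Taking the trace of a block costs a factor $\sqrt n$.

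By Fact B, each function exceeds its mean by $\gamma n$ with probability $\exp(-\Omega(n^2))$. For a large constant $n$, a union bound gives a family $R$ such that
$$f_{j,S}(R)<\mathbb Ef_{j,S}+\gamma n\qquad\text{for all instances, all }j\text{ and all }S.$$
These are finitely many open conditions, so $R$ can be taken rational. It is a constant-size object, which we build into the reduction. The reduction is thus deterministic and runs in polynomial time.

Suppose the value is at most $\delta$. For every $k$-set $S$, the matrix $V_S$ is square, and
$$\begin{aligned}\ln\Delta(V_S)&\le\sum_jf_{j,S}(R)+\gamma k\le\sum_j\mathbb Ef_{j,S}+2\gamma k\\&\le\mathbb E\ln\det(\gamma^2I+V_S^\top V_S)+3\gamma k\le-(1-8\gamma)k.\end{aligned}$$
The last expectation is in the fully independent model, and the last step uses Jensen's inequality and Lemma 8. Choosing $\gamma$ with $e^{1-8\gamma}>\rho$ proves Theorem 3. $\square$

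**Corollary 9.** For every $1<\rho<\sqrt e$, it is NP-hard to approximate within $\rho^k$ the largest volume of a simplex with vertices among given points of $\mathbb Q^k$.

*Proof.* Add the origin to the vectors of Theorem 3. By cofactor expansion, $k!$ times the largest volume lies between $\sqrt{\mathrm{OPT}}$ and $(k+1)\sqrt{\mathrm{OPT}}$. $\square$

This matches the ratio $e^{k/2+o(k)}$ of [N].

## 6. The role of PIH: proof of Theorem 4

### Part (a)

Ohsaka [O, Section 5.2] maps an instance of the W[1]-hard Grid Tiling problem, with $r$ cells, to a rational Gram matrix. After scaling to unit diagonal, it has the following properties.

- If the instance is solvable, some $r$ vectors are orthonormal.
- Otherwise, any $r$ vectors include two from the same cell or two inconsistent neighbors. Their inner product is at least $1/8$.

In the second case, Fischer's inequality bounds the Gram determinant of any $m$ vectors by $(63/64)^{\lfloor m/r\rfloor}$.

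Take the direct sum of $M$ copies and put $k=Mr$. A solvable instance gives $\mathrm{OPT}=1$. If a $k$-set takes $m_t$ vectors from copy $t$, then
$$\sum_t\lfloor m_t/r\rfloor\ge\frac{k-M(r-1)}r=\frac k{r^2}.$$
So an unsolvable instance gives $\mathrm{OPT}\le2^{-k/(45r^2)}$. Choose $M$ with $g(Mr)\ge45r^2$. $\square$

### Part (b)

Use the normalization of Section 2, and let $G=B^\top B$. Then $G^{-1}$ has diagonal entries at most 1, and $G\succeq I/k$. Fix a small rational $\gamma>0$ and a constant $\delta>0$ with $48\sqrt\delta\le\gamma^4$.

**Regularization.** We claim that every $k$-tuple $Y$ of input vectors satisfies
$$\det(Y^\top Y+\gamma^3I)\le(1+\gamma)^{3k}\,\mathrm{OPT}.\tag{7}$$

Take a subtuple $Y_T$ of size $k-m$, and project $B$ onto its orthogonal complement to get $B'$. By interlacing, the $m$ largest eigenvalues of $B'^\top B'$ dominate the $m$ smallest eigenvalues of $G$. The product of the latter is at least $\binom km^{-1}$, because the $m\times m$ principal minors of $G^{-1}$ are at most 1.

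So some $m$ columns of $B'$ have Gram determinant at least $\binom km^{-2}$. Adding the corresponding columns of $B$ to $Y_T$ shows that $\Delta(Y_T)\le\binom km^2\mathrm{OPT}$. Expanding the left side of (7) in principal minors bounds it by $\sum_m\binom km^3\gamma^{3m}\,\mathrm{OPT}$, which proves (7).

**Discretization.** For $C\in[-2,2]^{k\times k}$ and PSD $K$ with diagonal at most 4, define
$$\Phi(C,K)=\det(C^\top GC+K+\gamma^3I).$$
For a tuple $Y$, let $C_Y$ have columns $c(y_i)$, and let $K_Y$ be the Gram matrix of the $r(y_i)$. Then $\Phi(C_Y,K_Y)$ is the left side of (7).

By Cauchy–Binet, $\Phi$ is a linear combination of minors of $G$, whose coefficients are fixed polynomials in $(C,K)$. Each minor has absolute value at most $k^k\det G$. So there is a computable $\eta=\eta(k)\le\gamma^4/(6k)$ such that entrywise changes of at most $\eta$ change $\Phi$ by at most $\frac12\det G\le\frac12\mathrm{OPT}$. Below, closeness of matrices is entrywise.

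**Sketches.** Compute approximate coordinates for the vectors $r(x)$. Multiply them by a random matrix with $d$ rows and 4-wise independent entries $\pm d^{-1/2}$, drawn from a sample space of size $\mathrm{poly}(dN)$ [AMS]. Inner products are preserved in expectation, with variance $O(1/d)$. Round the images to a fine net $\Omega$ of the ball of radius 3, obtaining a random map $\psi$ from input vectors to $\Omega$.

Say that $\psi$ *fails* on a pair $x,y$, possibly with $x=y$, if
$$|\langle\psi(x),\psi(y)\rangle-\langle r(x),r(y)\rangle|>\eta.$$
By Chebyshev's inequality, we can choose $d$ and $\Omega$ depending only on $k$ so that each pair fails with probability at most $1/(20k^2)$. Chernoff's bound and the method of conditional expectations then give, in FPT time, a list of $O_k(\log N)$ maps such that each pair fails on at most a $1/(10k^2)$ fraction of the list.

As in [KLM], split the list into $L=L(k)$ equal groups, taking its length to be a multiple of $L$. Choose $L$ so large that the group size $b$ satisfies $|\Omega|^{kb}=O_k(N)$. Call a group *good* for a tuple $Y$ if more than half of its maps fail on no pair from $Y$. Every tuple has at least $4L/5$ good groups.

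**The constraint problems.** Enumerate $(C,K)$ in a rational $\eta$-net of the domain of $\Phi$, and all sets $\mathcal L$ of at least $4L/5$ groups. For each choice, form the following instance, discarding it if a variable has an empty range.

- For $i\in[k]$, a variable $y_i$ ranges over the input vectors $x$ with $c(x)$ within $\eta$ of column $i$ of $C$.
- For each group in $\mathcal L$, a variable ranges over tables $(\omega_{\psi,i})$ with entries in $\Omega$, indexed by the maps $\psi$ of the group and by $i\in[k]$. We allow only tables in which, for more than half of the $\psi$, the Gram matrix of $(\omega_{\psi,i})_i$ is within $2\eta$ of $K$.
- The constraint between $y_i$ and a group requires $\omega_{\psi,i}=\psi(y_i)$ for all $\psi$ in the group.

Run the assumed FPT algorithm for Gap-2CSP$_\delta$ on each instance. Output the largest $\Phi(C,K)$ over the accepted instances.

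**Correctness.** Let $V$ be optimal. If $(C,K)$ is within $\eta$ of $(C_V,K_V)$ and $\mathcal L$ consists of the groups good for $V$, the instance is satisfiable. So the output is at least $\mathrm{OPT}/2$.

Conversely, an accepted instance has an assignment, with tuple $Y$, that violates at most a $\delta$ fraction of the constraints. At least $2L/5$ groups in $\mathcal L$ have at most $2\delta k$ violated constraints each, and one of these groups is good for $Y$. Some map in that group both fails on no pair from $Y$ and satisfies the table's Gram condition. So $K_Y$ is within $3\eta$ of $K$ on $T\times T$, for a set $T$ with $|T|\ge(1-2\delta)k$.

For a PSD matrix $R^\top R$ with diagonal at most 4, zeroing the rows and columns outside $T$ changes it in trace norm by at most $2\|R\|_F\|R_{*,T^c}\|_F\le12\sqrt\delta\,k$. Hence $K-K_Y$ has trace norm at most $24\sqrt\delta\,k+3\eta k^2\le\gamma^4k$. By (1) and (7),
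$$\Phi(C,K)\le e^{\gamma k}\Phi(C,K_Y)\le2e^{4\gamma k}\,\mathrm{OPT}.$$

We have thus estimated OPT within $4e^{4\gamma k}$. For small $\gamma$, this is at most $\rho^k$ once $k$ exceeds a constant. Smaller $k$ are handled by brute force. $\square$
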